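\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\mathbb{Q}_{\ell}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\kb}{\overline{k}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\res}{\operatorname{res}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{conjecture}[equation]{Conjecture}

\title[The Tate conjecture without semisimplicity]{The Tate conjecture under finitely generated field extensions, without semisimplicity}
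\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\ell$-adic Tate conjecture in any given codimension holds over all finitely generated fields of characteristic $p$ as soon as it holds over the finite fields of characteristic $p$. No semisimplicity of Frobenius is assumed. If one assumes only the standard conjecture of Lefschetz type up to that codimension, then the Tate conjecture for a variety follows from the Tate conjecture for one smooth reduction or, over a global function field, for the components of one semistable reduction.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $k$ is a finitely generated field of characteristic $p\geq 0$, with prime field $k_0$, algebraic closure $\kb$ and absolute Galois group $\pi_1(k)$, and $\ell$ is a prime different from $p$. The algebraic closures of $k_0$ in $k$ and in $\kb$ are denoted by $F$ and $\Fb$. Varieties are reduced, separated and of finite type, but need not be connected.

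For a smooth $k$-variety $Z$, a class in $H^{2i}(Z_{\kb},\Ql(i))$ is called \emph{algebraic} if it lies in the $\Ql$-span $CH^i_\ell(Z_{\kb})$ of the cycle classes. It is a \emph{Tate class} if its stabilizer in $\pi_1(k)$ is open. Tate classes on a variety over $\Fb$ are defined by means of any model over a finite extension of $k_0$.

\subsection{Conjectures}
We use the notation of \cite{Amb18} for the conjectures of Tate and Grothendieck--Serre; see \cite{Tat94} for background.

\begin{conjecture}
Every smooth proper $k$-variety $Z$ has the following properties.
\begin{itemize}
\item $T(Z,i,\ell)$: all Tate classes in $H^{2i}(Z_{\kb},\Ql(i))$ are algebraic.
\item $S(Z,i,\ell)$: $H^{2i}(Z_{\kb},\Ql(i))$ is a semisimple $\pi_1(k)$-module.
\item $WS(Z,i,\ell)$: the invariants form a direct summand of this module.
\end{itemize}
\end{conjecture}

The symbol $T(k,i,\ell)$ stands for $T(Z,i,\ell)$ for all smooth proper varieties $Z$ over all finite extensions of $k$, and likewise for $S$ and $WS$. We also need a weak form of Grothendieck's standard conjecture of Lefschetz type \cite{Kle94}.

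\begin{conjecture}
Every connected smooth projective $\Fb$-variety $X$, of dimension $d$, has the following property.
\begin{itemize}
\item $A(X,i,\ell)$: $\dim CH^j_\ell(X)=\dim CH^{d-j}_\ell(X)$ for all $j\leq\min(i,d/2)$.
\end{itemize}
\end{conjecture}

We write $A(k_0,i,\ell)$ if this holds for all such $X$. By the hard Lefschetz theorem \cite[Th\'eor\`eme 4.1.1]{Del80}, the equality says that the injection $\eta^{d-2j}:CH^j_\ell(X)\to CH^{d-j}_\ell(X)$ given by an ample class $\eta$ is bijective. Thus $A(k_0,i,\ell)$ follows from the standard conjecture of Lefschetz type over $\Fb$. It also follows from $T(k_0,i,\ell)$; see Corollary \ref{cor:middle}.

\subsection{Passing from the prime field to finitely generated fields}
\subsubsection{Main result}
For $p>0$, Ambrosi \cite[Theorem 1.2.1]{Amb18} deduced $T(k,i,\ell)$ from $T(\F_p,i,\ell)$ together with $WS(\F_p,i,\ell)$. We show that the second hypothesis is unnecessary, in every codimension.

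\begin{theorem}\label{thm:main}
For every $i$, the statements $T(k_0,i,\ell)$ and $T(k,i,\ell)$ are equivalent. In particular, if $p>0$, then $T(\F_p,i,\ell)$ alone implies $T(k,i,\ell)$.

More precisely, for each connected smooth proper $k$-variety $Z$ there is a smooth projective $\Fb$-variety $X$, of dimension $\dim Z+\operatorname{trdeg}(k/k_0)$, such that $T(X,i,\ell)$ implies $T(Z,i,\ell)$ for every $i$.
\end{theorem}

\subsubsection{A single closed fibre}
The remaining hypothesis can be weakened too. Apart from its consequence $A(k_0,i,\ell)$, the Tate conjecture is needed for only one reduction of $Z$, and this reduction may be singular.

A \emph{regular model} of a smooth proper $k$-variety $Z$ is a proper flat morphism $f:\cZ\to\cK$ of smooth $F$-varieties, where $\cK$ is connected with function field $k$ and the generic fibre of $f$ is $Z$.

\begin{theorem}\label{thm:fibre}
Assume $A(k_0,i,\ell)$. Let $f:\cZ\to\cK$ be a regular model of a smooth proper $k$-variety $Z$. Suppose that, for one point $t\in\cK(\Fb)$, there is a surjective morphism $D\to\cZ_t$ from a smooth proper $\Fb$-variety $D$ satisfying $T(D,i,\ell)$.
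\begin{enumerate}
\item Every class in $H^{2i}(Z_{\kb},\Ql(i))^{\pi_1(k)}$ is algebraic.
\item If $\cZ_t$ is smooth, or if $\cK$ is a curve and $\cZ_t$ is a reduced divisor with normal crossings, then $T(Z,i,\ell)$ holds.
\end{enumerate}
\end{theorem}

For example, if the components of $\cZ_t$ are smooth, one can take for $D$ their disjoint union. The same method gives the variational form of the Tate conjecture.

\begin{theorem}\label{thm:var}
Assume $A(k_0,i,\ell)$. Let $f:\cZ\to U$ be a smooth proper morphism, with $U$ a connected smooth $\Fb$-variety. If a global section of $R^{2i}f_*\Ql(i)$ is algebraic at one closed point, then it comes from an algebraic class on $\cZ$.
\end{theorem}

For some varieties no form of the Tate conjecture has to be assumed.

\begin{corollary}\label{cor:abelian}
Let $p>0$, and assume the standard conjecture of Lefschetz type for $\ell$-adic cohomology over $\overline{\F}_p$. Then $T(Z,i,\ell)$ holds for all $i$ in each of the following cases.
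\begin{enumerate}
\item $Z$ is an abelian variety over a finitely generated field of characteristic $p$.
\item $Z$ has a regular model over a curve, one of whose closed geometric fibres is a reduced divisor with normal crossings, with smooth components whose even cohomology is algebraic.
\end{enumerate}
\end{corollary}

\subsubsection{Varieties of dimension $2i$}
For divisors, it is enough to prove the Tate conjecture for surfaces over the prime field (\cite[Theorem 4.3]{Mor19}, \cite{Amb18}, \cite{Kah22}). Theorem \ref{thm:main} identifies exactly what must be added in higher codimension.

\begin{corollary}\label{cor:middle}
The statement $T(k,i,\ell)$ holds if and only if $A(k_0,i,\ell)$ holds and $T(W,i,\ell)$ holds for all smooth projective $\Fb$-varieties $W$ of dimension $2i$.
\end{corollary}

Two questions are not settled here. For $i\geq2$, we do not know whether $A(k_0,i,\ell)$ can be dropped from Corollary \ref{cor:middle}. Nor do we prove that the Tate conjecture implies semisimplicity when $p>0$: our arguments avoid semisimplicity and do not establish it.

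\subsection{Earlier results}
\subsubsection{Characteristic zero}
For $p=0$, the passage to finitely generated extensions goes back to Andr\'e \cite[Section 5]{And96}. The cohomology of a smooth compactification of the total space of a family maps onto the monodromy invariants of a fibre. This surjection splits in Andr\'e's category of motives, which is semisimple because of the Hodge--Riemann relations. Using the same positivity, Moonen \cite{Moo19} proved that in characteristic zero the Tate conjecture in all codimensions implies semisimplicity. Our proofs cover $p=0$ at no extra cost, but we claim novelty only for $p>0$.

\subsubsection{Positive characteristic}
Ambrosi \cite{Amb18} adapted Andr\'e's argument by means of alterations and weights. He lifts a Tate class to the generalized eigenspace of Frobenius for the eigenvalue $1$ on a smooth projective variety over a finite field, and then uses $WS$ to see that the lift is fixed. For $i=1$ the condition $WS$ follows from $T$, so he obtains Theorem \ref{thm:main} for divisors. Kahn \cite{Kah22} gave another proof for divisors, valid in all characteristics, which rests on the equality of homological and numerical equivalence in codimension one. The semisimplicity conjecture itself passes from finite to finitely generated fields by \cite{Fu99}.

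\subsubsection{Algebraic classes in families}
In characteristic zero, the deformation of algebraic classes under the standard conjecture of Lefschetz type is due to Abdulali \cite{Abd94} and Andr\'e \cite{And96}. In characteristic $p$, Andr\'e \cite{And06} studied deformations of motivated cycles. Milne proved the analogue of Theorem \ref{thm:var} for abelian schemes over a complete curve \cite[Proposition 2.1]{Mil20}, and deduced Corollary \ref{cor:abelian}(1) over finite fields \cite[Theorem 3.2]{Mil20}. To reach arbitrary function fields one has to allow families that degenerate. For divisors, a crystalline variational Tate conjecture was proved by Morrow \cite{Mor19}.

The Tate conjecture for abelian varieties over finite fields has recently been obtained unconditionally, by combining the preprint \cite{OAI26} with \cite{Mil99}; see \cite[Theorem 3.1]{Mil26}. With this input, Corollary \ref{cor:abelian}(1) in codimension $i$ requires only $A(\F_p,i,\ell)$.

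\section{Proof of Theorems \ref{thm:main}, \ref{thm:fibre} and \ref{thm:var}}
For a variety $W$ over $\Fb$ we write $H^j(W)$ for $H^j(W,\Ql)$. We fix an isomorphism $\Ql(1)\simeq\Ql$ over $\Fb$ and omit twists. Whenever a Galois action or a Tate class is mentioned, cohomology of degree $2j$ is understood to be twisted by $\Ql(j)$. The compatibility of cycle classes with pull-backs, proper push-forwards and products is used freely; see \cite{Del77}.

\subsection{Strategy}
As in \cite{Amb18}, we alter a compactification of the total space of a model of $Z$. This gives a smooth projective variety $X$. We arrange that $X$ maps to a projective compactification $Y$ of the base, of dimension $r$. The cohomology of $X$ then carries two Lefschetz operators: an ample class $\eta$ on $X$, and the pull-back $h$ of an ample class on $Y$. By the decomposition theorem, each of them satisfies a hard Lefschetz theorem on the graded space of the perverse filtration. This double Lefschetz structure is the one studied by de Cataldo and Migliorini \cite{dCM05}.

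The main point is Lemma \ref{lem:key}. Suppose that a subspace $M\subseteq H^*(X)$ is stable under $\eta$ and $h$ and has equal dimensions in complementary degrees. If $h^rx\in M$, then $x$ agrees on the general fibre with an element of $M$. Tate classes form such a subspace unconditionally, and this replaces $WS$. Algebraic classes form one, in the relevant degrees, under $A(X,i,\ell)$. Since $h^r$ is a multiple of the class of a fibre, the algebraicity of $h^rx$ can be checked on any one fibre.

Our comparison of dimensions is in the spirit of \cite[Proposition 2.1]{Mil20}. For Tate classes, one could instead use Deligne's splitting \cite{Del94} and the decomposition theorem over a finite field, as in \cite{dCHL18}. Kahn \cite{Kah22} uses Deligne's splitting over the smooth locus of the family.

\subsection{Preliminary reductions}
Let $U$ be a connected smooth affine $\Fb$-variety and $\cZ$ a connected smooth $\Fb$-variety. Let $f:\cZ\to U$ be a proper flat morphism which is smooth over a dense open subset $U^\circ$. Put $I^j:=H^0(U^\circ,R^jf_*\Ql)$, and let
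\[
e:H^j(\cZ)\longrightarrow I^j
\]
be the restriction to the fibres. All these data descend to a finite extension of $k_0$, so it makes sense to speak of Tate classes in $I^{2i}$. Our results follow from the next proposition.

\begin{proposition}\label{prop:key}
There are a connected smooth projective $\Fb$-variety $X$ with $\dim X=\dim\cZ$ and a graded linear map $\rho:H^*(X)\to H^*(\cZ)$, preserving algebraic classes and Tate classes, with the following properties for every $i$.
\begin{enumerate}
\item The map $e\rho:H^{2i}(X)\to I^{2i}$ is surjective, and every Tate class in $I^{2i}$ is the image of a Tate class.
\item Assume $A(X,i,\ell)$. Let $t\in U(\Fb)$, and let $\nu:D\to\cZ$ be a morphism with image $\cZ_t$, where $D$ is smooth and proper. If $y\in H^{2i}(\cZ)$ and $\nu^*y$ is algebraic, then $e(y)=e\rho(x)$ for an algebraic class $x\in H^{2i}(X)$.
\end{enumerate}
\end{proposition}

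We first deduce the statements of the introduction. When the total space is disconnected, we apply the proposition to each component and take for $X$ the disjoint union of the resulting varieties.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A finite extension of $k$ does not affect $T(Z,i,\ell)$, so we may suppose that $\pi_1(k)$ fixes all Tate classes on $Z$. Spread $Z$ out to a smooth proper morphism $\cZ\to\cK$, with $\cK$ smooth, affine and geometrically connected over $F$, and apply Proposition \ref{prop:key} over $\Fb$. Smooth proper base change gives
\begin{equation}\label{eq:inv}
H^{2i}(Z_{\kb},\Ql(i))^{\pi_1(k)}=(I^{2i})^{\pi_1(F)}.
\end{equation}
By Proposition \ref{prop:key}(1), a Tate class $z$ on $Z$ is therefore the restriction to $Z_{\kb}$ of $\rho(x)$, for some Tate class $x$ on $X$. If $T(X,i,\ell)$ holds, then $x$, $\rho(x)$ and $z$ are algebraic. In particular $T(k_0,i,\ell)$ implies $T(k,i,\ell)$.

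Conversely, let $W$ be smooth and proper over $\Fb$. The isomorphism $H^{2i}(W)\simeq H^{2i}(W_{\kb},\Ql)$ sends Tate classes to Tate classes. It also identifies $CH^i_\ell(W)$ with $CH^i_\ell(W_{\kb})$. Indeed, a cycle on $W_{\kb}$ spreads out over a connected smooth $\Fb$-variety, and has the same class as its fibre at a general closed point. So $T(k,i,\ell)$ implies $T(W,i,\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibre}]
(1) Replace $\cK$ by an affine neighbourhood of $t$, and apply Proposition \ref{prop:key} over $\Fb$. By \eqref{eq:inv}, an invariant class $z$ is a Tate class in $I^{2i}$. Part (1) of the proposition gives a Tate class $y\in H^{2i}(\cZ_{\Fb})$ with $e(y)=z$. The pull-back of $y$ to $D$ is a Tate class, hence algebraic. By part (2) of the proposition, $z$ is the restriction of an algebraic class on $\cZ_{\Fb}$.

(2) The action of $\pi_1(k)$ on the Tate classes of $H^{2i}(Z_{\kb},\Ql(i))$ has finite image. Let $k'/k$ be the Galois extension defined by its kernel. If $\cZ_t$ is smooth, then $k'/k$ is unramified near $t$ by smooth proper base change. In the other case the reduction at $t$ is semistable, so inertia acts unipotently on the cohomology of $Z_{\kb}$ (\cite{RZ82}; see \cite[Section 3]{Ill94}). A unipotent operator of finite order is trivial, so again $k'/k$ is unramified near $t$.

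After shrinking $\cK$ around $t$, its normalization $\cK'$ in $k'$ is finite \'etale over $\cK$. Then $\cZ\times_{\cK}\cK'$ is a regular model of $Z_{k'}$ having $\cZ_t$ as a closed geometric fibre, and (1) applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Let $\zeta$ be a section which is algebraic at $t$. Cycles extend from open subsets, and a section of a lisse sheaf on $U$ is determined by one stalk. So we may replace $U$ by an affine neighbourhood of $t$. Write $\zeta=e(y)$ using Proposition \ref{prop:key}(1), and apply Proposition \ref{prop:key}(2) with $D=\cZ_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:abelian}]
Under the hypothesis, abelian varieties over finite fields of characteristic $p$ satisfy the Tate conjecture \cite[Theorem 3.2]{Mil20}. In case (1), apply Theorem \ref{thm:fibre}(2) to an abelian scheme with generic fibre $Z$. In case (2), apply it with $D$ the disjoint union of the components of the given fibre.
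\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:middle}]
Let $X$ be a connected smooth projective $\Fb$-variety of dimension $d$, with hyperplane class $\eta$.

Suppose that $T(k,i,\ell)$ holds, so that $T(k_0,i,\ell)$ holds by Theorem \ref{thm:main}. Only $A(X,i,\ell)$ has to be checked. Let $j\leq\min(i,d/2)$. From $T(X\times\PP^{i-j},i,\ell)$ we get $T(X,j,\ell)$. By hard Lefschetz, an algebraic class of codimension $d-j$ is $\eta^{d-2j}x$ for a Tate class $x$, which is then algebraic. This proves $A(X,i,\ell)$.

For the converse, by Theorem \ref{thm:main} it suffices to prove $T(X,i,\ell)$. If $d\leq 2i$, it follows from $T(X\times\PP^{2i-d},i,\ell)$. If $d>2i$, a Tate class $x\in H^{2i}(X)$ is algebraic on a smooth linear section of dimension $2i$. Pushing forward, we find that $\eta^{d-2i}x$ is algebraic, and then so is $x$ by $A(X,i,\ell)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
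Put $d:=\dim\cZ$, $r:=\dim U$ and $n:=d-r$.

\subsubsection{Compactification and alteration}
Let $Y$ be an integral projective variety containing $U$ as a dense open subset. By Nagata's theorem, $\cZ$ is a dense open subset of an integral variety $\overline{\cZ}$ which is proper over $Y$. Since $f$ is proper, $\cZ$ is the whole preimage of $U$ in $\overline{\cZ}$. By \cite[Theorem 4.1]{dJ96} there is a surjective, generically finite morphism $X\to\overline{\cZ}$ with $X$ connected, smooth and projective. Let $\delta$ be its degree and $\pi:X\to Y$ the composite morphism. Setting $X_U:=\pi^{-1}(U)$, we obtain a proper morphism
\[
g:X_U\longrightarrow\cZ,\qquad\text{with } fg=\pi|_{X_U}.
\]
The generic fibre of $\pi$ need not be smooth, and we do not require it to be.

As $X_U$ and $\cZ$ are smooth of the same dimension, there is a trace morphism $Rg_*\Ql\to\Ql$, which induces the Gysin map $g_*$. Its composite with $\Ql\to Rg_*\Ql$ is an endomorphism of the constant sheaf on the connected variety $\cZ$. It equals $\delta$, as one sees over an open subset where $g$ is finite and flat. Define
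\[
\rho(x):=\delta^{-1}g_*(x|_{X_U}).
\]
This map preserves algebraic classes. It preserves Tate classes because $X$ and $g$ descend to a finite extension of $k_0$.

Choose a dense open subset $V\subseteq U^\circ$ on which all the sheaves $R^j\pi_*\Ql$ are lisse. Put $J^j:=H^0(V,R^j\pi_*\Ql)$, and let
\[
\res:H^j(X)\longrightarrow J^j
\]
be the restriction to the fibres. Since $U^\circ$ is normal, $I^j=H^0(V,R^jf_*\Ql)$. Applying $R^jf_*$ to $\Ql\to Rg_*\Ql\to\Ql$ gives maps $g^*:I^j\to J^j$ and $g_*:J^j\to I^j$ with $g_*g^*=\delta$ and $e\rho=\delta^{-1}g_*\res$. Hence, for $x\in H^j(X)$ and $\zeta\in I^j$,
\begin{equation}\label{eq:trace}
\res(x)=g^*\zeta\quad\Longrightarrow\quad e\rho(x)=\zeta.
\end{equation}

\subsubsection{The decomposition theorem}
Let $\eta\in H^2(X)$ and $h\in H^2(Y)$ be the classes of ample line bundles. We also write $h$ for $\pi^*h$. Put $K:=R\pi_*\Ql[d]$, and let $\cP^a:={}^pH^a(K)$ be its perverse cohomology sheaves.

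\begin{fact}[\cite{BBD82}]\label{fact:bbd}
\leavevmode
\begin{enumerate}
\item The perverse sheaves $\cP^a$ are semisimple, and the spectral sequence $H^b(Y,\cP^a)\Rightarrow H^{d+a+b}(X)$ degenerates.
\item For $a\geq0$, the morphism $\eta^a:\cP^{-a}\to\cP^a$ is an isomorphism.
\item For all $a$ and all $b\geq0$, the map $h^b:H^{-b}(Y,\cP^a)\to H^b(Y,\cP^a)$ is an isomorphism.
\end{enumerate}
\end{fact}

If $p>0$, then $K$ and the $\cP^a$ come from pure objects over a finite field. Part (1) is then \cite[5.3.8, 5.4.5]{BBD82}. Parts (2) and (3) are the relative hard Lefschetz theorem \cite[5.4.10]{BBD82}, applied to $\pi$ and to the structure morphism of $Y$. If $p=0$, one passes to $\mathbb C$ and uses \cite[6.2.5, 6.2.10]{BBD82}. All three statements can be checked after extending the coefficient field. They are statements over $\Fb$ and make no assertion about the Galois action.

Let $P_aH^j(X)$ be the image of $H^{j-d}(Y,{}^p\tau_{\leq a}K)$ in $H^j(X)$. By Fact \ref{fact:bbd}(1), the graded pieces of this increasing filtration are
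\[
G^{a,b}:=\gr^P_aH^{d+a+b}(X)=H^b(Y,\cP^a).
\]
The class $\eta$ defines a morphism $K\to K[2]$, so $\eta P_a\subseteq P_{a+2}$. The class $h$ acts functorially on the cohomology of all complexes on $Y$, so $hP_a\subseteq P_a$. They induce commuting operators
\[
\eta:G^{a,b}\to G^{a+2,b},\qquad h:G^{a,b}\to G^{a,b+2}
\]
on $G:=\bigoplus G^{a,b}$. By Fact \ref{fact:bbd}(2) and (3),
\begin{equation}\label{eq:twoHL}
\eta^a:G^{-a,*}\xrightarrow{\ \sim\ }G^{a,*},\qquad h^b:G^{*,-b}\xrightarrow{\ \sim\ }G^{*,b}\qquad(a,b\geq0).
\end{equation}

\begin{lemma}\label{lem:edge}
One has $G^{a,b}=0$ for $|b|>r$. Moreover $H^j(X)=P_{j-n}H^j(X)$, and $\res$ induces an isomorphism $G^{j-n,-r}\simeq J^j$. In particular $\res$ is surjective. Its kernel is killed by $h^r$.
\end{lemma}

\begin{proof}
Let $\iota:V\to Y$ be the inclusion. On $V$, the perverse truncations of $K$ are the ordinary ones, renumbered by $r$. Thus $\cP^a|_V=\mathcal L[r]$ with $\mathcal L=R^{a+n}\pi_*\Ql|_V$. By semisimplicity,
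\[
\cP^a=\iota_{!*}(\mathcal L[r])\oplus\mathcal Q,
\]
where $\mathcal Q$ is perverse and supported on $Y\setminus V$. This set has dimension less than $r$, so $\mathcal Q$ has no cohomology sheaves in degrees $\leq-r$. The first summand has none in degrees $<-r$, and its cohomology sheaf in degree $-r$ is $\iota_*\mathcal L$. Therefore $G^{a,b}=0$ for $b<-r$, and restriction to $V$ identifies $G^{a,-r}$ with $H^0(V,\mathcal L)=J^{a+n}$. The vanishing for $b>r$ follows from \eqref{eq:twoHL}.

Now $\gr_a^PH^j(X)=G^{a,j-d-a}$ vanishes for $a>j-n$, so $H^j(X)=P_{j-n}H^j(X)$. The composite $H^j(X)\to G^{j-n,-r}\simeq J^j$ is $\res$, because truncation commutes with restriction to $V$. Hence $\ker(\res)=P_{j-n-1}H^j(X)$. The operator $h^r$ sends this space into $P_{j-n-1}H^{j+2r}(X)$, whose graded pieces are groups $G^{a,b}$ with $b>r$ and so vanish.
\end{proof}

From now on we identify $J^j$ with $G^{j-n,-r}$.

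\subsubsection{The two Lefschetz operators}
Write $\gr H^j:=\bigoplus_{a+b=j-d}G^{a,b}$. In this section $\eta+h$ denotes the sum of the two operators on $G$.

\begin{lemma}\label{lem:sum}
For $j\leq d$, the map $(\eta+h)^{d-j}:\gr H^j\to\gr H^{2d-j}$ is bijective.
\end{lemma}

\begin{proof}
For $a\geq0$ let $Q_a$ be the kernel of $\eta^{a+1}:G^{-a,*}\to G^{a+2,*}$. The first isomorphisms in \eqref{eq:twoHL} give the Lefschetz decomposition $G=\bigoplus_{a\geq0}\bigoplus_{s=0}^a\eta^sQ_a$. Since $h$ commutes with $\eta$, the second isomorphisms restrict to each $Q_a$, which therefore has a Lefschetz decomposition with respect to $h$. So $G$ is a direct sum of bigraded modules
\[
\Ql[\eta,h]/(\eta^{a+1},h^{b+1}),
\]
each generated in bidegree $(-a,-b)$. Such a module is the cohomology ring of $\PP^a\times\PP^b$, with its middle degree placed in total degree $0$. The lemma follows from the hard Lefschetz theorem for $\PP^a\times\PP^b$.
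\end{proof}

\begin{lemma}\label{lem:key}
Let $M=\bigoplus_jM^j\subseteq H^*(X)$ be a graded subspace stable under $\eta$ and $h$. Assume that
\[
\dim M^j=\dim M^{2d-j}\qquad\text{for all even }j\leq\min(2i,n).
\]
If $x\in H^{2i}(X)$ and $h^rx\in M$, then $\res(x)\in\res(M^{2i})$.
\end{lemma}

\begin{proof}
Give $M$ the filtration induced by $P$. Then $\gr M$ is a bigraded subspace of $G$, stable under $\eta$ and $h$. By Lemma \ref{lem:edge}, $\gr M\cap J^j=\res(M^j)$.

Let $j\leq\min(2i,n)$ be even. The bijection of Lemma \ref{lem:sum} sends $\gr M^j$ into $\gr M^{2d-j}$, and these spaces have the same dimension. Hence, for $u\in\gr H^j$,
\begin{equation}\label{eq:divide}
(\eta+h)^{d-j}u\in\gr M\quad\Longrightarrow\quad u\in\gr M.
\end{equation}
We claim that, for the same $j$ and for $u\in J^j$,
\begin{equation}\label{eq:claim}
\eta^{n-j}h^ru\in\gr M\quad\Longrightarrow\quad u\in\gr M.
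\end{equation}
We argue by induction on $j$. There is nothing to prove for $j<0$, since then $J^j=0$. By \eqref{eq:twoHL}, the map $\eta^{n-j+2}:J^{j-2}\to J^{2n-j+2}$ is bijective. So we can write
\[
u=u_0+\eta v,\qquad v\in J^{j-2},\qquad \eta^{n-j+1}u_0=0.
\]
Then $\eta^{n-j+2}h^rv=\eta\cdot\eta^{n-j}h^ru$ lies in $\gr M$, and $v\in\gr M$ by induction. It follows that $\eta^{n-j}h^ru_0\in\gr M$. Now $u_0$ is killed by $\eta^{n-j+1}$ and, by Lemma \ref{lem:edge}, by $h^{r+1}$. As $d-j=(n-j)+r$, only one term of the binomial expansion survives:
\[
(\eta+h)^{d-j}u_0=\binom{d-j}{r}\eta^{n-j}h^ru_0\in\gr M.
\]
By \eqref{eq:divide}, $u_0\in\gr M$. This proves \eqref{eq:claim}.

Finally, let $x$ be as in the statement and put $u:=\res(x)$. The element $h^rx$ lies in $M\cap P_{2i-n}H^{2i+2r}(X)$, and its class in $G^{2i-n,r}$ is $h^ru$. So $h^ru\in\gr M$. If $2i\leq n$, multiply by $\eta^{n-2i}$ and apply \eqref{eq:claim} with $j=2i$. If $2i>n$, use \eqref{eq:twoHL} to write $u=\eta^{2i-n}v$ with $v\in J^{2n-2i}$, and apply \eqref{eq:claim} to $v$ with $j=2n-2i$. In both cases $u\in\gr M\cap J^{2i}=\res(M^{2i})$.
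\end{proof}

\subsubsection{Lifting Tate classes}
We prove Proposition \ref{prop:key}(1). Let $\zeta\in I^{2i}$. By Lemma \ref{lem:edge} there is an $x\in H^{2i}(X)$ with $\res(x)=g^*\zeta$, and then $e\rho(x)=\zeta$ by \eqref{eq:trace}. So $e\rho$ is surjective.

Suppose that $\zeta$ is a Tate class. Choose a finite extension $F'$ of $k_0$ over which all our varieties, morphisms and line bundles are defined, and such that $\pi_1(F')$ fixes $\zeta$. For $\sigma\in\pi_1(F')$ we have $\res(\sigma x-x)=0$, and hence $h^r(\sigma x-x)=0$ by Lemma \ref{lem:edge}. So $h^rx$ is a Tate class.

Let $M\subseteq H^*(X)$ be the sum of the spaces of Tate classes in all even degrees. It is stable under $\eta$ and $h$. The hard Lefschetz isomorphisms $\eta^{d-j}:H^j(X)\to H^{2d-j}(X)$ are $\pi_1(F')$-equivariant, so $\dim M^j=\dim M^{2d-j}$ for all $j$. By Lemma \ref{lem:key} there is a Tate class $x'$ with $\res(x')=g^*\zeta$. By \eqref{eq:trace}, $e\rho(x')=\zeta$.

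\subsubsection{Lifting algebraic classes}
We prove Proposition \ref{prop:key}(2). Choose $x\in H^{2i}(X)$ with $\res(x)=g^*e(y)$. It suffices to show that $h^rx$ is algebraic. Indeed, by $A(X,i,\ell)$, Lemma \ref{lem:key} then applies to $M=\bigoplus_jCH^j_\ell(X)$. It gives an algebraic class $x'$ with $\res(x')=g^*e(y)$, and $e\rho(x')=e(y)$ by \eqref{eq:trace}. We compute $h^rx$ after three observations.

\smallskip
(a) \emph{The map $\theta:=\nu^*\rho:H^*(X)\to H^*(D)$ is induced by an algebraic correspondence.} Since $g$ is proper, its graph $\Gamma\simeq X_U$ is closed in $X\times\cZ$. By the projection formula,
\[
\rho(w)=\delta^{-1}\mathrm{pr}_{2*}\big([\Gamma]\cdot\mathrm{pr}_1^*w\big).
\]
Push-forward along the projection $X\times\cZ\to\cZ$ commutes with base change by $\nu$. So $\theta$ is induced by the algebraic class $\delta^{-1}(\mathrm{id}\times\nu)^*[\Gamma]$ on $X\times D$. In particular its transpose ${}^t\theta:H^*(D)\to H^*(X)$ under Poincar\'e duality preserves algebraic classes.

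\smallskip
(b) \emph{The class $h^r$ is a multiple of the class of any fibre.} All closed points $s$ of $U$ have the same class $[s]$, which generates $H^{2r}_c(U)$. As $H^{2r}_c(U)\to H^{2r}(Y)$ is an isomorphism, there is a $\lambda\in\Ql$ such that $h^r\in H^{2r}(X)$ is the image of $\lambda\pi^*[s]\in H_c^{2r}(X_U)$.

Take $s\in V$. The class $\pi^*[s]$ comes from cohomology with support in $X_s$, on which $H^*(X_U)$ acts through $H^*(X_s)$. By the choice of $x$ and proper base change, $x$ and $g^*y$ have the same restriction to $X_s$. Therefore, in $H^*_c(X_U)$,
\[
\pi^*[s]\cdot x|_{X_U}=\pi^*[s]\cdot g^*y=g^*\big(f^*[t]\cdot y\big).
\]

\smallskip
(c) \emph{Integration over $\cZ_t$ can be carried out on $D$.} As $f$ is flat, $f^*[t]\in H^{2r}_c(\cZ)$ is the class of the $n$-dimensional cycle $[\cZ_t]$, taken with its multiplicities. Each component of $\cZ_t$ is the image of an $n$-dimensional closed subvariety of $D$. So there is an $n$-dimensional cycle $c$ on $D$, with rational coefficients, such that $\nu_*c=[\cZ_t]$. For $\beta\in H^{2n}(\cZ)$ the projection formula gives
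\[
\int_{\cZ}f^*[t]\cdot\beta=\int_D[c]\cdot\nu^*\beta.
\]

\smallskip
Now let $w\in H^{2n-2i}(X)$. Using (b), the adjunction between $g^*$ and $g_*$, and (c), we get
\begin{align*}
\int_Xh^rx\cdot w
&=\lambda\int_{X_U}g^*\big(f^*[t]\cdot y\big)\cdot w|_{X_U}\\
&=\lambda\delta\int_{\cZ}f^*[t]\cdot y\cdot\rho(w)
=\lambda\delta\int_D[c]\cdot\nu^*y\cdot\theta(w).
\end{align*}
By Poincar\'e duality on $X$,
\[
h^rx=\lambda\delta\;{}^t\theta\big([c]\cdot\nu^*y\big).
\]
The class $\nu^*y$ is algebraic by assumption, so $h^rx$ is algebraic by (a). The proof of Proposition \ref{prop:key} is complete. \qed

\end{document}
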